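\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\def\leq{\leqslant}
\def\geq{\geqslant}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{que}{Question}
\newcommand{\bb}{\mathbb}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Stable holomorphicity of Lefschetz fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $g\geq 3$, a holomorphic Lefschetz fibration of genus $g$
over $\bb P^1$ is constructed such that every Lefschetz fibration of
genus $g$ becomes holomorphic after fibre sum with sufficiently many
copies of it. There are no restrictions on the genus of the base, on
the singular fibres, or on the monodromy. Such a theorem was known
for fibrations of genus two over the sphere.
\end{abstract}

\maketitle

\section*{Introduction}
Let $f:X\to B$ be a smooth map, with connected fibres, of a closed
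oriented four-manifold onto a closed connected oriented surface. It
is called a {\it Lefschetz fibration} if its critical points lie in
distinct fibres, it has the form $(z_1,z_2)\mapsto z_1z_2$ in
positively oriented complex coordinates near each of them, and no
vanishing cycle bounds a disc in the fibre. The set of critical
points may be empty. The {\it genus} of $f$ is the genus $g$ of a
regular fibre. Two fibrations are {\it isomorphic} if they differ by
orientation preserving diffeomorphisms of the total spaces and of
the bases. We call $f$ {\it holomorphic} if it is a morphism of a
non-singular complex projective surface onto a curve. The {\it fibre
sum} $f\#f'$ of two fibrations of the same genus is obtained by
deleting a neighbourhood of a regular fibre from each of them and
gluing the boundaries fibrewise.

By Donaldson's theorem \cite{D}, every closed symplectic
four-manifold has a blow-up which is a Lefschetz fibration over the
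sphere. So the comparison of Lefschetz fibrations with holomorphic
ones is a form of the comparison of symplectic four-manifolds with
algebraic surfaces. Over the sphere, all fibrations of genus one
with singular fibres are holomorphic (Moishezon and Livn\'e
\cite{Mo}). Siebert and Tian \cite{ST} proved the same in genus two
when the fibres are irreducible and the monodromy is transitive. On
the other hand, non-holomorphic fibrations exist for every $g\geq 2$
(\cite{OS}, \cite{Sm}, \cite{Ko}), and some are not even fibre sums
of holomorphic ones (for recent examples, see \cite{BH}).

This leads to the problem of {\it stable holomorphicity}, which grew
out of the work of Smith \cite{Sm}: does every Lefschetz fibration
become holomorphic after fibre sum with a suitable holomorphic
fibration? Auroux \cite{A1} gave a positive answer for fibrations of
genus two over the sphere. A stabilization theorem for braid
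factorizations, which bears on the hyperelliptic case, is due to
Kharlamov and Kulikov \cite{KK}. For $g\geq 3$, Auroux \cite{A2} and
Endo, Hasegawa, Kamada and Tanaka \cite{EHKT} classified fibrations
up to fibre sums with certain universal fibrations. These theorems
do not say whether a stable class contains a holomorphic fibration,
and as far as we know the problem has remained open for every
$g\geq 3$. One difficulty is that for large $g$ no rational curve
passes through a general point of the moduli space of curves, so the
usual smoothing of unions of free rational curves is not available
there. We prove

\begin{thm}\label{main}
For each $g\geq 3$ there is a holomorphic Lefschetz fibration
$f_0:W\to\bb P^1$ of genus $g$ with the following property. For
every Lefschetz fibration $f:X\to B$ of genus $g$ there is $n_0$
such that, for all $n\geq n_0$ and for every complex structure on
$B$, the fibre sum $f\#nf_0$ of $f$ and $n$ copies of $f_0$ is
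isomorphic to a holomorphic fibration over the complex curve $B$.
This fibre sum does not depend on the gluings.
\end{thm}

In particular, every closed symplectic four-manifold has a blow-up
whose fibre sum with a projective surface is diffeomorphic to a
projective surface. Every surface bundle over a surface, with fibre
of genus at least three, becomes a projective surface in the same
way, without blow-ups.

The method comes from Kulikov's study \cite{Ku} of factorizations in
finite groups. There, two factorizations with the same product in
the associated $C$-group are shown to become equal after
multiplication by a third one, and the third one is absorbed by a
power of a canonical central element. We apply this to the mapping
class group. The new point is that the canonical element can be
assembled from finitely many holomorphic fibrations which generate
all stable classes and whose fibre sums remain holomorphic.

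In section 1, we describe the factorization semigroup of Dehn twists
and its $C$-group. In section 2, we show that multiplication of
rational curves in an algebraic torus realizes fibre sums
holomorphically. In section 3, we construct the generating
fibrations, from trigonal curves if $g\geq5$ and from complete
intersections if $g=3,4$. Theorem \ref{main} is proved in section 4.

\section{The semigroup of Dehn twists}
\subsection{Factorizations}
Let $\Sigma$ be a closed oriented surface of genus $g\geq3$ and $M$
its mapping class group. A {\it curve} on $\Sigma$ is an isotopy
class of essential simple closed curves, and $T_c$ is the
right-handed Dehn twist about $c$. Put $m=[g/2]$. A curve has {\it
type} $0$ if it is non-separating, and type $h$, $1\leq h\leq m$, if
it bounds a subsurface of genus $h$. The group $M$ acts transitively
on the curves of each type, and it is generated by the twists of
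type $0$. The hyperelliptic relation expresses the inverse of such a
twist as a product of twists of type $0$. Hence
\begin{itemize}
\item[$(*)$] every element of $M$ is a product of right-handed
twists of type $0$, and also a product of inverses of such twists.
\end{itemize}

The {\it factorization semigroup} $S$ is the monoid with generators
$x_c$, one for each curve, and relations
$$x_a\cdot x_b=x_{T_a(b)}\cdot x_a .$$
Let $\alpha:S\to M$ send $x_c$ to $T_c$, and put
$S_1=\alpha^{-1}(1)$. Denote by $M_s$ the subgroup of $M$ generated
by the twists in a word representing $s$; it does not depend on the
word. The group $M$ acts on $S$ by $\varphi(x_c)=x_{\varphi(c)}$,
and the relations give
\begin{equation}\label{move}
s\cdot x_c=x_{\alpha(s)(c)}\cdot s,\qquad
x_c\cdot s=T_c(s)\cdot x_c .
\end{equation}

A Lefschetz fibration of genus $g\geq 2$ is determined up to
isomorphism by its monodromy homomorphism \cite{Ma}. Thus each
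$s\in S_1$ defines a fibration $X(s)$ over the sphere, all
fibrations over the sphere arise in this way, and products in $S_1$
correspond to fibre sums. For a closed surface $B$, denote by $B(s)$
the fibre sum of the trivial fibration $\Sigma\times B\to B$ and
$X(s)$.

An element $w\in S_1$ is called {\it universal} if $M_w=M$ and $w$
has factors of all types $0,\dots,m$. The next lemma is a version of
statements in \cite{Ku} and \cite{A2}.

\begin{lem}\label{univ}
The elements of $S_1$ are central in $S$. If $w$ is universal, then
\begin{itemize}
\item[$(i)$] $\varphi(w)=w$ for all $\varphi\in M$;
\item[$(ii)$] for each $p\in S$ of length $l$ there is $p'\in S$
such that $p\cdot p'=w^l$.
\end{itemize}
\end{lem}
\begin{proof}
Centrality follows from (\ref{move}). Let $x_c$ be a factor of $w$.
Moving it to the left, we get $w=x_c\cdot w'$, where
$\alpha(w')=T_c^{-1}$. The element $\alpha(T_c(w'))=T_c^{-1}$ fixes
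$c$, so by (\ref{move})
$$w=T_c(w')\cdot x_c=x_c\cdot T_c(w')=T_c(w).$$
These twists generate $M$, which proves $(i)$. By $(i)$, for every
curve $c$ we can write $w=x_c\cdot w_c$. If $p\cdot p'=w^l$, then
$w^{l+1}=p\cdot w\cdot p'=(p\cdot x_c)\cdot w_c\cdot p'$, and $(ii)$
follows by induction.
\end{proof}

By $(i)$, the fibre sum of any fibration with $X(w)$ does not depend
on the gluing.

\subsection{The $C$-group}
Let $\widehat M$ be the group with generators $y_c$, one for each
curve, and relations $y_ay_by_a^{-1}=y_{T_a(b)}$. It is the
$C$-group of $M$ equipped with the set of Dehn twists, in the sense
of \cite{Ku}. Let $\pi:\widehat M\to M$ send $y_c$ to $T_c$ and put
$K=\ker\pi$. We have
\begin{equation}\label{conj}
\gamma y_c\gamma^{-1}=y_{\pi(\gamma)(c)}\qquad
\text{for all }\gamma\in\widehat M,
\end{equation}
so $K$ is central. Denote by $s\mapsto[s]$ the homomorphism
$S\to\widehat M$ which sends $x_c$ to $y_c$. The following is the
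case of $\widehat M$ of a theorem on arbitrary $C$-groups.

\begin{thm}[{Kulikov \cite[\S3]{Ku}}]\label{kul}
For $s,s'\in S$ we have $[s]=[s']$ if and only if
$s\cdot p=s'\cdot p$ for some $p\in S$.
\end{thm}

For $s\in S_1$, let $\delta_h(s)$ be the number of its factors of
type $h$ and $\sigma(s)$ the signature of $X(s)$. Put
$$\lambda(s)=\frac14\Big(\sigma(s)+\sum_{h=0}^m\delta_h(s)\Big),
\qquad I(s)=(\lambda(s),\delta_0(s),\dots,\delta_m(s)).$$
The Euler number of $X(s)$ is $e=\sum\delta_h(s)-4(g-1)$. Since
$X(s)$ is almost complex, $\sigma+e$ is divisible by $4$, so
$I(s)\in\bb Z^{m+2}$. By Novikov additivity,
$I(s\cdot s')=I(s)+I(s')$. If $X(s)$ is a holomorphic fibration
$f:X\to\bb P^1$, then
$$\lambda(s)=\chi(\mathcal O_X)+g-1=\deg f_*\omega_{X/\bb P^1}.$$

The next proposition is the form of the stable classification
(\cite{A2}, \cite{EHKT}) that we need.

\begin{prop}\label{gen}
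Let $s_1,\dots,s_r\in S_1$. If the vectors $I(s_j)$ generate
$\bb Z^{m+2}$, then the elements $[s_j]$ generate $K$.
\end{prop}
\begin{proof}
We show first that $K$ is generated by $m+2$ elements. Let
$\widehat M_0$ be the subgroup generated by the $y_c$ for the $2g+1$
Humphries curves $c$. It maps onto $M$, so by (\ref{conj}) it
contains all $y_c$ of type $0$. For $1\leq h\leq m$, one generator
of type $h$ lies in a coset $\widehat M_0\kappa_h$ with
$\kappa_h\in K$, and then by (\ref{conj}) all of them do. Hence $K$
is generated by $\kappa_1,\dots,\kappa_m$ and $K\cap\widehat M_0$.
The last group is central, so it is generated by the values in
$\widehat M_0$ of the relators of Wajnryb's presentation of $M$
(\cite[Theorem 5.3]{FM}). Apart from one $3$-chain relation and one
lantern relation, this presentation consists of braid relations and
of relations saying that some word commutes with a word representing
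a twist. The braid relations hold in $\widehat M$ by (\ref{conj}).
So do the commutation relations, since $K$ is central and an element
of $M$ commuting with $T_c$ fixes $c$. Thus $K\cap\widehat M_0$ is
generated by two elements.

Next, $I$ induces a homomorphism on $K$. Using
$y_a^{-1}y_b=y_{T_a^{-1}(b)}y_a^{-1}$, we can write any element of
$K$ as $[s][s']^{-1}$ with $s,s'\in S$. By $(*)$, after multiplying
$s$ and $s'$ on the right by the same element, we may assume that
$s,s'\in S_1$. So $K$ is the group of fractions of the monoid
$[S_1]$. If $s,s'\in S_1$ and $[s]=[s']$, then $s\cdot p=s'\cdot p$
by Theorem \ref{kul}. By $(*)$ we may take $p\in S_1$, and then
additivity gives $I(s)=I(s')$. Therefore $I$ defines a homomorphism
$K\to\bb Z^{m+2}$.

This homomorphism is onto by assumption. Since $K$ is an abelian
group with $m+2$ generators, it is an isomorphism.
\end{proof}

\subsection{Bases of positive genus}
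The following argument is familiar from the theory of branched
coverings (compare \cite{KK2}).

\begin{lem}\label{base}
Let $w$ be universal and let $f:X\to B$ be a Lefschetz fibration of
genus $g$. Then the fibre sum of $f$ and some number of copies of
$X(w)$ is isomorphic to $B(s)$ for some $s\in S_1$.
\end{lem}
\begin{proof}
Let $q$ be the genus of $B$. Choose simple loops
$\gamma_1,\dots,\gamma_{2q}$ which avoid the critical values, meet
only at their common base point, and cut $B$ into a disc. Form the
fibre sum with $X(w)$ over a small disc lying next to $\gamma_i$, on
a fixed side of it. Since $w=x_c\cdot w_c$ for every $c$, this disc
contains a critical value which is joined to $\gamma_i$ by an arc
with any prescribed vanishing cycle of type $0$. Push $\gamma_i$
along the arc across this critical value. We get a system of loops
of the same kind. The monodromy along $\gamma_i$ is multiplied by
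$T_c^{\pm1}$, where the curve $c$ of type $0$ is at our disposal and
the sign depends only on the side. The monodromy along the other
loops is unchanged.

By $(*)$, after finitely many such steps the monodromy along every
$\gamma_i$ is trivial. The fibration is then trivial over a
neighbourhood of the loops, and the complement of this neighbourhood
is a disc. So the fibration has the form $B(s)$.
\end{proof}

\section{Families of curves over a torus}
\subsection{Admissible vectors}
We start with a standard consequence of the stable reduction
theorem.

\begin{claim}\label{ext}
Consider a smooth projective family of curves of genus $g$ over the
complement of a finite set in a non-singular projective curve $B$.
If each local monodromy is either trivial or a right-handed Dehn
twist, then the family extends to a holomorphic Lefschetz fibration
over $B$.
\end{claim}
\begin{proof}
Take the relatively minimal non-singular projective model. The local
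monodromies are unipotent on homology, so its fibres are reduced and
have only nodes (Grothendieck's criterion and \cite[\S2]{DM}). The
monodromy around a fibre with $k$ nodes is the product of $k$
right-handed twists about disjoint essential curves. Such a product
is trivial only for $k=0$, and it is a single twist only for $k=1$.
\end{proof}

Let $A$ be a finite set, $\bb T=(\bb C^*)^A$, and let $D$ be an
irreducible Laurent polynomial on $\bb T$. A {\it model} is a smooth
projective family of curves of genus $g$ over
$\bb T^\circ=\{D\neq0\}$ whose monodromy along a meridian of the
hypersurface $\{D=0\}$ is a right-handed twist of type $0$.

For $\nu\in\bb Z^A$, put $t^\nu=(t^{\nu(v)})_{v\in A}\in\bb T$ and
write
$$D(t^\nu u)=t^{e(\nu)}\big(D_\nu(u)+O(t)\big),$$
where the Laurent polynomial $D_\nu$ is not zero. Let $c(t)$ be a
holomorphic germ in $\bb T$ with $D_\nu(c(0))\neq0$. Then
$t^\nu c(t)\in\bb T^\circ$ for small $t\neq0$. The monodromy of the
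family along this arc around $t=0$ depends, up to conjugation, only
on $\nu$. Indeed, $c(t)$ can be deformed to the constant $c(0)$, and
the set $\{D_\nu\neq0\}$ is connected. We call it the {\it
monodromy of} $\nu$. The vector $\nu$ is {\it admissible} if its
monodromy is trivial or is a right-handed twist.

A {\it balanced list} is a finite list $R=(\nu_1,\dots,\nu_k)$ of
admissible vectors with $\sum\nu_i=0$. Choose distinct points
$t_1,\dots,t_k\in\bb C$ and put
$$b(t)=\prod_{i=1}^k(t-t_i)^{\nu_i}\in\bb T .$$
Note that $b(\infty)=1$. For $u\in\bb T$ we have
\begin{equation}\label{P}
D(u\,b(t))=P(u,t)\prod_{i=1}^k(t-t_i)^{e(\nu_i)},
\end{equation}
where $P$ is polynomial in $t$ and Laurent polynomial in $u$. We say
that $u$ is {\it regular} for $R$ if $D(u)\neq0$, $P(u,t_i)\neq0$
for all $i$, and all roots of $P(u,\cdot)$ are simple.

\begin{claim}\label{reg}
A general point $u\in\bb T$ is regular. For general $u$, the points
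$u\,b(t)$ at the roots of $P(u,\cdot)$ avoid any given proper
Zariski closed subset of $\{D=0\}$.
\end{claim}
\begin{proof}
Up to a non-zero constant, $P(u,t_i)$ is the value of $D_{\nu_i}$ at
a fixed translate of $u$, so it is not identically zero. The map
$(u,t)\mapsto u\,b(t)$ from $\bb T\times(\bb C\setminus\{t_i\})$ to
$\bb T$ is a submersion. Hence the preimage of $\{D=0\}$ is a
reduced hypersurface, and the preimage of a proper closed subset of
$\{D=0\}$ has dimension less than $\dim\bb T$. It remains to apply
generic smoothness to the projection to $u$.
\end{proof}

Let $u$ be regular, and pull the model back by $t\mapsto u\,b(t)$.
The local monodromy at a root of $P(u,\cdot)$ is a twist of type
$0$, and at $t_i$ it is the monodromy of $\nu_i$. By Claim
\ref{ext}, we obtain a holomorphic Lefschetz fibration over
$\bb P^1$. Its fibre over $\infty$ is the curve of the model over
$u$. Identifying this curve with $\Sigma$, we get an element
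$s_R\in S_1$.

In what follows we use finitely many lists in one model. The point
$u$ and its identification with $\Sigma$ are common to all of them,
and $u$ and all the points $t_i$ are chosen in general position.

\subsection{Products and fibre sums}
The next construction is similar to the addition of configurations
of zeros used for spaces of rational curves on toric varieties (see
\cite{Gu}).

\begin{prop}\label{sum}
Let $R_1,\dots,R_r$ be balanced lists and put $s_j=s_{R_j}$. Let $B$
be a non-singular projective curve of genus $q$, and let
$n_j\geq2q+1$ for $j=1,\dots,r$. Then
$B(s_1^{n_1}\cdot\ldots\cdot s_r^{n_r})$ is isomorphic to a
holomorphic fibration over $B$.
\end{prop}
\begin{proof}
Let $b_j$ and $P_j$ be the functions associated with $R_j$. Choose a
ball $U\subset\bb T^\circ$ centred at $u$. Since $b_j(\infty)=1$,
there is $\rho$ such that
\begin{equation}\label{ball}
u\prod_{j=1}^r b_j(\tau_j)\in U\quad\text{whenever all }
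\tau_j\in\bb P^1\text{ satisfy }|\tau_j|\geq\rho .
\end{equation}
In particular, the points $t_i$ of $R_j$ and the roots of
$P_j(u,\cdot)$ lie in the disc $|t|<\rho$.

By the Riemann--Roch theorem, there is a rational function $z_j$ of
degree $n_j$ on $B$. Subtracting general constants, we may assume
that all zeros of $z_1,\dots,z_r$ are simple and distinct. For small
$\varepsilon>0$, consider the rational map
$$a_\varepsilon=u\prod_{j=1}^r b_j(z_j/\varepsilon):
B\dashrightarrow\bb T$$
and pull the model back by it.

The set $\{|z_j|\leq\rho\varepsilon\}$ consists of $n_j$ small
discs, and all these discs, for all $j$, are disjoint. By
(\ref{ball}), their complement is mapped to $U$. So over the
complement the family is smooth and differentiably trivial, with
fibre identified with $\Sigma$.

On one of the discs belonging to $z_j$, use the coordinate
$t=z_j/\varepsilon$, $|t|\leq\rho$. There
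$a_\varepsilon=u\,c_\varepsilon(t)\,b_j(t)$, where $c_\varepsilon$
is the product of the other factors. This is a holomorphic map to
$\bb T$, defined on a slightly larger disc, and it tends uniformly
to $c_0=1$ as $\varepsilon\to0$. By (\ref{P}),
$$D(a_\varepsilon)=P_j(u\,c_\varepsilon(t),t)
\prod_i(t-t_i)^{e(\nu_i)} .$$
By Rouch\'e's theorem, for small $\varepsilon\geq 0$ the first factor
has only simple roots in the disc. They depend continuously on
$\varepsilon$, and they avoid the points $t_i$ and the boundary
circle. Therefore each local monodromy is trivial or a right-handed
twist. Moreover, letting $\varepsilon$ decrease to $0$ gives a
locally trivial deformation of the family over the punctured disc to
the family defined by $u\,b_j(t)$, during which the boundary circle
stays in $U$. So the monodromy factorization over the disc is $s_j$.

By Claim \ref{ext}, the family extends to a holomorphic Lefschetz
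fibration over $B$. Its monodromy is trivial outside the discs, and
$n_j$ of the discs carry the factorization $s_j$. Since the $s_j$
are central, it is isomorphic to
$B(s_1^{n_1}\cdot\ldots\cdot s_r^{n_r})$.
\end{proof}

\section{Holomorphic generators}
In this section we prove

\begin{thm}\label{generators}
For each $g\geq3$ there are a model of genus $g$ and balanced lists
$R_1,\dots,R_r$ such that the vectors $I(s_{R_j})$ generate
$\bb Z^{m+2}$ and $M_{s_{R_j}}=M$ for some $j$.
\end{thm}

Denote by $e_v$, $v\in A$, the standard basis of $\bb Z^A$, and put
$\one=\sum e_v$.

\subsection{Curves on toric surfaces}\label{toric}
Let $\Delta\subset\bb R^2$ be the lattice polygon of an ample line
bundle $L$ on a non-singular toric surface $Y$. Suppose that
$\Delta$ has $g$ interior lattice points, and put
$A=\Delta\cap\bb Z^2$. A point $a\in\bb C^A=H^0(Y,L)$ defines the
curve $\sum a_vx^v=0$ on $Y$. The singular curves form an
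irreducible hypersurface $\{D=0\}$. Its general point is an
irreducible curve with one node, and the monodromy along a meridian
is a twist of type $0$ (see \cite[\S2.1]{CL}). This hypersurface is
the cone over the dual variety of $Y$, so it is not a hyperplane.
Thus the family of these curves is a model, and the vectors $e_v$
have trivial monodromy. So do the multiples of $\one$, since they
only rescale the equation.

The balanced list consisting of all $e_v$ and $-\one$ defines a
general pencil in $|L|$. By Zariski's theorem, a general pencil has
the same monodromy group as the whole linear system. We use the
following part of the main result of \cite{CL}.

\begin{thm}[Cr\'etois and Lang]\label{cl}
If the interior lattice points of $\Delta$ are not collinear and
$K_Y\otimes L$ has no root of order greater than one, then the
monodromy group of $|L|$ is the whole mapping class group.
\end{thm}

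A {\it chord of genus $h$} is a segment which joins two lattice
points of $\partial\Delta$, contains no other lattice point, and
divides $\Delta$ into polygons $\Delta_1$ and $\Delta_2$ with $h$
and $g-h$ interior lattice points, where $0<h<g$. Let $\ell$ be the
integral affine function with primitive gradient which vanishes on
the chord and is non-negative on $\Delta_1$. Put
$\nu=\max(0,\ell)$. We regard $\nu$ both as a function on $\Delta$
and as a vector in $\bb Z^A$.

\begin{lem}\label{chord}
The monodromy of $\nu$ is a right-handed twist of type
$\min(h,g-h)$.
\end{lem}
\begin{proof}
We use the usual toric degeneration of Mumford and Viro. Let
$\mathcal Y$ be the toric threefold of the polyhedron
$\{(v,k)\mid v\in\Delta,\ k\geq\nu(v)\}$, and let
$t:\mathcal Y\to\bb C$ be the last monomial. The fibres over
$t\neq0$ are copies of $Y$. The fibre over $0$ is the union of the
toric surfaces $Y_1$ and $Y_2$ of $\Delta_1$ and $\Delta_2$, which
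meet along the curve corresponding to the chord.

The primitive normals to the facets are $(-\nabla\ell,1)$, $(0,0,1)$,
and the vectors $(\eta,0)$, where $\eta$ is a primitive normal to an
edge of $\Delta$. The normals of any two adjacent facets are part of
a basis of $\bb Z^3$. Hence, outside the torus-fixed points,
$\mathcal Y$ is non-singular and $t$ has the local form $z_1z_2$
along $Y_1\cap Y_2$ and $z_1$ at the other points of $Y_1\cup Y_2$.

For general $u$, the surface $\sum u_vt^{\nu(v)}x^v=0$ meets $Y_i$
in the curve $\sum_{v\in\Delta_i}u_vx^v=0$. This curve is
non-singular and connected, avoids the fixed points, and is
transversal to the toric boundary. Its genus is the number of
interior lattice points of $\Delta_i$. The two curves meet in one
point, since the chord has lattice length one. So near $t=0$ the
surface is non-singular, and $t$ has a single Lefschetz critical
point on it, which joins curves of genera $h$ and $g-h$.
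\end{proof}

Fix an integer $n>\max_\Delta\nu$. Let $R(\nu)$ be the balanced list
which consists of $\nu$, of $-n\one$, and of $n-\nu(v)$ copies of
$e_v$ for each $v\in A$. For a continuous function $\varphi$ on
$\Delta$, put
$$\Lambda(\varphi)=\sum_{v\in A\setminus\partial\Delta}\varphi(v),
\qquad
\Theta(\varphi)=6\int_\Delta\varphi-2\int_{\partial\Delta}\varphi
+\sum_{v\text{ a vertex}}\varphi(v),$$
where the edges are measured by lattice length.

\begin{lem}\label{inv}
The element $s=s_{R(\nu)}$ has exactly one factor of positive type,
and this type is $\min(h,g-h)$. Moreover,
$$\lambda(s)=\Lambda(n-\nu),\qquad\delta_0(s)=\Theta(n-\nu).$$
\end{lem}
\begin{proof}
The first statement follows from Lemma \ref{chord}. Change the
coordinate on $\bb P^1$ so that $\nu$ is placed at $t=0$ and
$-n\one$ at $t=\infty$. The family is then given by
$$F=\sum_{v\in A}t^{\nu(v)}p_v(t)x^v=0,$$
where the $p_v$ are general polynomials of degrees $n-\nu(v)$. So
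$F$ is a general Laurent polynomial with Newton polytope
$$\Pi=\{(v,k)\mid v\in\Delta,\ \nu(v)\leq k\leq n\}.$$

We use two formulas of Khovanskii \cite{Kh} for a general
hypersurface in $(\bb C^*)^d$ with $d$-dimensional Newton polytope.
Its Euler number is $(-1)^{d-1}d!$ times the volume of the polytope.
For $d=3$, a non-singular projective model has irregularity zero,
and its geometric genus is the number of interior lattice points of
the polytope.

The second formula gives
$\chi(\mathcal O)=1+\Lambda(n-\nu-1)=1-g+\Lambda(n-\nu)$ for the
total space of the fibration. Hence $\lambda(s)=\Lambda(n-\nu)$.

Let $Z$ be the surface $F=0$ in $Y\times\bb C^*$. By Claim \ref{reg},
the singular fibres of $Z\to\bb C^*$ are $\delta_0(s)$ irreducible
curves with one node each. Since $e(\bb C^*)=0$, we get
$e(Z)=\delta_0(s)$. On the other hand, stratify $Y$ by its orbits.
The part of $Z$ over the orbit of a face $\Gamma$ of $\Delta$ is a
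general hypersurface in $(\bb C^*)^{\dim\Gamma+1}$. Its Newton
polytope is the part of $\Pi$ over $\Gamma$, which has volume
$\int_\Gamma(n-\nu)$. Summing the first formula over the faces gives
$e(Z)=\Theta(n-\nu)$.
\end{proof}

\subsection{The case $g\geq5$}
Choose $\beta\in\{1,2,3\}$ with $\beta\equiv1-g\pmod3$, and put
$d=g+2-\beta$. Then $d=\beta+3\epsilon$ for an integer
$\epsilon\geq0$. We have $d\geq5$ and $d>m+1$. Let $\Delta$ be the
trapezoid with vertices
$$(0,0),\quad(3,0),\quad(3,\beta),\quad(0,d).$$
It is the polygon of an ample line bundle on the Hirzebruch surface
$\bb F_\epsilon$. Its interior lattice points form two non-empty
columns, of $\beta+2\epsilon-1$ and $\beta+\epsilon-1$ points, so
there are $g$ of them and they are not collinear. The bundle
$K_Y\otimes L$ has degree one on the ruling. By Theorem \ref{cl},
the list defining a general pencil has monodromy group $M$.

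If $i\not\equiv j\pmod3$, the segment from $(0,i)$ to $(3,j)$
contains no other lattice point. It crosses the two columns at
non-integral heights whose sum is $i+j$, so $i+j-1$ interior lattice
points lie below it. Thus for each $h=1,\dots,m$ there is a chord of
genus $h$: take $(i,j)=(h+1,0)$ if $h\not\equiv2\pmod3$, and
$(i,j)=(h,1)$ otherwise.

Consider also the following four chords. Here $(\xi,\eta)$ are the
coordinates on $\bb R^2$, and the last column of the table is
$\Theta(\nu)$, written as the sum of its three terms.
$$\begin{array}{c|c|c|c|c}
\text{chord}&\ell&h&\Lambda(\nu)&\Theta(\nu)\\ \hline
(0,2),\ (3,1)&6-\xi-3\eta&2&3&63-42+9=30\\
(0,5),\ (2,0)&10-5\xi-2\eta&2&4&100-70+10=40\\
(0,3),\ (3,1)&9-2\xi-3\eta&3&7&117-66+12=63\\
(0,4),\ (3,0)&12-4\xi-3\eta&3&8&144-84+12=72
\end{array}$$
Form the lists $R(\nu)$ for all these chords, with the same $n$. By
Lemma \ref{inv}, the difference of the vectors $I$ for the first two
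rows is $(1,10,0,\dots,0)$, and for the last two rows it is
$(1,9,0,\dots,0)$. These two vectors generate
$\bb Z^2\oplus0\subset\bb Z^{m+2}$. The chords of genera $1,\dots,m$
give the standard basis of the quotient $\bb Z^m$. This proves
Theorem \ref{generators} for $g\geq5$.

\subsection{The cases $g=3$ and $g=4$}
If $g=3$, consider the weighted projective space $\bb P(1,1,1,2)$
with coordinates $x_0,x_1,x_2,y$. If $g=4$, consider $\bb P^3$ with
coordinates $x_0,\dots,x_3$. Let $V_1$ and $V_2$ be the spaces of
forms of degrees $2$ and $7-g$. Write $V_1\oplus V_2=\bb C^A$, where
$A=A_1\sqcup A_2$ is the set of monomials. A pair $(G_1,G_2)$
defines the curve $G_1=G_2=0$. Let $V'$ be the whole of $\bb C^A$ if
$g=4$, and the set where the coefficient of $y$ in $G_1$ is non-zero
if $g=3$.

The singular curves form an irreducible hypersurface $\{D=0\}$ in
$V'$. For $g=3$, elimination of $y$ is a trivial fibration of $V'$
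over the space of plane quartics, and the hypersurface is the
preimage of their discriminant. For $g=4$, the pairs singular at a
given point form an irreducible variety, given by two linear
equations and a rank condition on the two differentials, and
$\mathrm{GL}_4$ permutes the points transitively. For a fixed general
$G_1$, the surface $G_1=0$ is $\bb P^2$ or $\bb P^1\times\bb P^1$,
and $V_2$ cuts out on it the complete system of quartics or of
curves of bidegree $(3,3)$. So the monodromy along a meridian is a
twist of type $0$, and we have a model.

A general point of each coordinate hyperplane defines a non-singular
curve. (For $g=3$ and the coefficient of $y$ in $G_1$, it is a
double covering of a conic branched at eight points.) So the vectors
$e_v$ have trivial monodromy. Let $\one_i=\sum_{v\in A_i}e_v$, and
let $\mu(v)$ be the degree of the monomial $v$ in $x_0$. Integral
combinations of $\one_1$, $\one_2$ and $\mu$ also have trivial
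monodromy, since they rescale the equations and the coordinate
$x_0$.

For $i=1,2$, let $R_i$ consist of $-\one_i$ and the $e_v$ with
$v\in A_i$. The list $R_2$ defines a general pencil of plane
quartics or of curves of bidegree $(3,3)$. Its monodromy group is
$M$ by Theorem \ref{cl}. The list $R_1$ defines a general pencil in
the system $|-2K|$ on the del Pezzo surface $G_2=0$, which has
degree $g-1$. A Lefschetz pencil with $k$ base points on a rational
surface $Y$ has $\lambda=g$ and $e(Y)+k+4(g-1)$ singular fibres.
This gives the following values of $(\lambda,\delta_0)$:
$$\begin{array}{c|c|c}
&R_1&R_2\\ \hline
g=3&(3,26)&(3,27)\\
g=4&(4,33)&(4,34)
\end{array}$$

Let $R_3$ consist of $-\mu$ and of $\mu(v)$ copies of each $e_v$.
For $g=3$, the coefficient of $y$ in $G_1$ is constant along the
corresponding curve, so $y$ can be eliminated. In both cases we get
a family $f:X\to\bb P^1$ of irreducible, canonically embedded curves
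in a projective bundle $\bb P(E)$, where
$E=\mathcal O(\pm1)\oplus\mathcal O^{g-1}$. The sheaves
$\omega_{X/\bb P^1}$ and $\mathcal O_X(1)$ agree on every fibre, so
$f_*\omega_{X/\bb P^1}$ is the tensor product of $E$ and a line
bundle. Hence $\lambda\equiv\pm1\pmod g$. The three lists give no
factors of positive type, and therefore their vectors $I$ generate
$\bb Z^2\oplus0$.

It remains to find admissible vectors of types $1,\dots,m$. Choose
$A'\subset A$ as follows. If $g=3$, take $y\in A_1$ and the
monomials of $A_2$ which do not involve $y$. If $g=4$, take
$x_0x_3,x_1x_2\in A_1$ and sixteen monomials of $A_2$ which restrict
to the monomial basis of the forms of bidegree $(3,3)$ on the
quadric. On $\bb C^{A'}$, for fixed $G_1$, we have the family of
subsection \ref{toric} for the triangle with vertices
$(0,0),(4,0),(0,4)$ or for the square $[0,3]^2$. The triangle has
the chord from $(0,3)$ to $(2,0)$, of genus $1$. The square has the
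chords from $(0,2)$ to $(3,0)$ and to $(3,1)$, of genera $1$ and
$2$.

For the function $\nu$ of one of these chords, let $\tilde\nu$ be
$0$ on $A'\cap A_1$, equal to $\nu$ on $A'\cap A_2$, and equal to a
large integer $N$ outside $A'$. The polynomial $D$ is not
identically zero on $\bb C^{A'}$. So for large $N$ the initial form
$D_{\tilde\nu}$ involves only the coordinates in $A'$. Consequently,
on a small loop $t^{\tilde\nu}u$, $|t|=\mathrm{const}$, the other
coordinates can be shrunk to zero inside $V'\setminus\{D=0\}$. By
Lemma \ref{chord}, the monodromy of $\tilde\nu$ is a twist whose
type is the genus of the chord. The balanced list consisting of
$\tilde\nu$, $-N\one$ and $N-\tilde\nu(v)$ copies of each $e_v$
gives exactly one factor of positive type. These lists give the
standard basis of the quotient $\bb Z^m$, and Theorem
\ref{generators} is proved. \qed

\section{Stabilization}
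\subsection{Proof of Theorem \ref{main}}
Let $s_j=s_{R_j}$, $j=1,\dots,r$, be the elements given by Theorem
\ref{generators}, and put
$$w=s_1\cdot\ldots\cdot s_r .$$
We have $M_w=M$. Since the vectors $I(s_j)$ generate $\bb Z^{m+2}$,
every type occurs in $w$. So $w$ is universal. By Proposition
\ref{sum} with $B=\bb P^1$ and all $n_j=1$, the fibration $X(w)$ is
isomorphic to a holomorphic fibration $f_0:W\to\bb P^1$. By Lemma
\ref{univ}, fibre sums with $f_0$ do not depend on the gluings.

Let $f:X\to B$ be a Lefschetz fibration of genus $g$, and let $q$ be
the genus of $B$. By Lemma \ref{base}, there are $n'$ and $s\in S_1$
such that $f\#n'f_0$ is isomorphic to $B(s)$. By Proposition
\ref{gen},
$$[s]=[s_1]^{k_1}\cdots[s_r]^{k_r}$$
for some integers $k_j$. Choose $N\geq0$ such that $N+k_j\geq2q+1$
for all $j$. The elements $s\cdot w^N$ and
$s_1^{N+k_1}\cdot\ldots\cdot s_r^{N+k_r}$ have the same image in
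$\widehat M$. By Theorem \ref{kul}, they become equal after
multiplication on the right by some $p\in S$. By Lemma \ref{univ},
$p\cdot p'=w^l$ for some $p'$ and $l$. Since the $s_j$ are central,
it follows that
$$s\cdot w^n=s_1^{n+k_1}\cdot\ldots\cdot s_r^{n+k_r}
\qquad\text{for all }n\geq N+l .$$
Therefore $f\#(n'+n)f_0$ is isomorphic to
$B(s_1^{n+k_1}\cdot\ldots\cdot s_r^{n+k_r})$. By Proposition
\ref{sum}, this fibration is isomorphic to a holomorphic one, for
every complex structure on $B$. So we can take $n_0=n'+N+l$. \qed

\subsection{Two questions}
Our fibration $f_0$ has reducible fibres of all types, whereas the
fibration used in \cite{A1} in genus two has only irreducible ones.
Also, the number $l$ above depends on $f$, and the proof gives no
bound for it.

\begin{que}
Can $f_0$ be chosen with irreducible fibres for every $g\geq 3${\rm ?}
\end{que}

\begin{que}
For fibrations over the sphere, can $n_0$ be chosen to depend only
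on $g$ and on the number of singular fibres{\rm ?}
\end{que}

\end{document}
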